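\documentclass{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\diam}{diam}

\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}

\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\title[Functions compatible with all o-minimal structures]
{Functions compatible with all o-minimal expansions of the real field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

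\begin{abstract}
We determine, locally, the functions which can be added to every
o-minimal expansion of the real field without destroying o-minimality.
A function of $n$ real variables has this property on some box if and
only if it is analytic and differentially algebraic on some box. For the
positive direction we prove an analogue, in arbitrary codimension, of
Speissegger's theorem on Rolle leaves. It follows that every maximal
o-minimal structure defines all restricted Noetherian functions, and the
modular function $j$ on its fundamental domain. In contrast, there is a
maximal o-minimal structure which defines neither $\Gamma$ nor $\zeta$
on any interval.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{introduction}

Many o-minimal expansions of the real field have been discovered since
the 1980s, by quite different methods. We recall those which matter
here. The restricted analytic functions were treated in \cite{D1}, and
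the exponential function in \cite{W1}. In \cite{W2}, Wilkie combined
Khovanskii's finiteness theory \cite{Kh} with a general theorem of the
complement, and obtained o-minimality for the total Pfaffian functions.
Van den Dries and Speissegger constructed o-minimal structures defining
the Riemann zeta function on $(1,\infty)$ and the Gamma function on
$(0,\infty)$, see \cite{DS1}, \cite{DS2}. One might have hoped that all
o-minimal structures fit into a single one. Rolin, Speissegger and
Wilkie \cite{RSW} showed that they do not: two o-minimal expansions of
the real field need not have a common o-minimal expansion. Incompatible
structures arise even from trajectories of analytic vector fields near a
singular point \cite{RSS}.

So there are many maximal o-minimal structures, and the question is what
they have in common. In other words: which functions can be added to
\emph{every} o-minimal structure? We call such functions
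\emph{absolute}. Two results bear directly on this question. On the
positive side, Speissegger \cite{S} proved that the Rolle leaves of
definable foliations of codimension one can be added to any o-minimal
structure (see also \cite{KM}, and \cite{LS} for nested leaves). Hence
everything definable in the Pfaffian closure of the real field is
absolute. On the negative side, Le Gal \cite{LG} produced an o-minimal
structure which is incompatible with the restricted analytic functions.
The corresponding question for Hardy fields goes back to Boshernitzan,
who proved that the germs lying in all maximal Hardy fields are
differentially algebraic \cite{B1}, \cite{B2}.

In this paper we answer the question locally, in any number of
variables. We prove that \emph{a function is absolute on some box if and
only if it is analytic and differentially algebraic on some box}
(Theorem \ref{main}). The main difficulty is the ``if'' part. The graph
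of a differentially algebraic function comes from a leaf of a foliation
of high codimension, and there Rolle's theorem is not available. We
replace it by a computation of a topological degree. This shows that a
map has boundedly finite fibres as soon as its differential is invertible
and is definable up to a small relative error, although the map itself
need not be definable in any o-minimal structure.

\medskip\noindent
Here is the plan. Section \ref{reminder} collects the facts on o-minimal
structures which we use, and Section \ref{absolute} contains the basic
definitions. The bound on fibres is proved in Section \ref{fibres},
after some linear algebra in Section \ref{flags}. In Sections
\ref{admissible} and \ref{expansion} we derive from it a criterion for
adding a function to an arbitrary o-minimal structure. There we follow
the pattern of the Pfaffian theory: Khovanskii's reduction to critical
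points, and then the theorem of the complement of \cite{W2} and
\cite{KM}. Section \ref{examples} applies the criterion to integrable
systems, to Noetherian functions and to the modular function. In Section
\ref{omitting} we adapt Le Gal's construction to obtain structures which
are incompatible with prescribed functions. The two halves are put
together in Section \ref{characterization}.

\section{Reminder on o-minimal structures.}\label{reminder}

\noindent A \emph{structure} is always an expansion of the real ordered
field, and ``definable'' allows real parameters. Two structures with the
same definable sets are identified. A \emph{box} is a product of
nonempty bounded intervals, open unless we say otherwise. A \emph{Nash}
function is a semialgebraic analytic function. Norms are Euclidean. If
$\eta$ and $\theta$ are vector valued $1$-forms on a manifold, then
$|\eta|\leq\eps|\theta|$ means that
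$|\eta(\xi)|\leq\eps|\theta(\xi)|$ for every tangent vector $\xi$.

Let $\cR$ be an o-minimal structure. We use dimension theory and $C^k$
cell decomposition, also in definable families, without comment (cf.\
\cite{D2}). A $C^1$ cell of dimension $d$ is mapped diffeomorphically
onto an open cell of $\R^d$ by a coordinate projection, and it is
definably $C^1$ diffeomorphic to $\R^d$, uniformly in families. We also
need the following facts.

\begin{enumerate}
\item[(O1)] Given a definable family of compact sets, each with a fixed
number of distinguished subsets, there is $M\in\N$ such that each member
has a definable triangulation with at most $M$ simplices, compatible
with the distinguished subsets \cite[Chapters 8 and 9]{D2}.
\item[(O2)] Let $S'$ and $S$ be disjoint definable $C^1$ submanifolds.
Outside a definable subset of $S$ of smaller dimension, each $y\in S$
satisfies \emph{Whitney's condition} (a) for $(S',S)$: if $y_k\in S'$,
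$y_k\to y$ and $T_{y_k}S'\to T$, then $T_yS\subseteq T$
\cite[4.8]{DM}.
\item[(O3)] For every $k\in\N$, each closed definable subset of $\R^n$
is the zero set of a definable $C^k$ function on $\R^n$
\cite[4.22]{DM}.
\end{enumerate}

The next statement is Wilkie's theorem of the complement \cite{W2}, in
the form given to it by Karpinski and Macintyre.

\begin{Thm}[\cite{KM}]\label{complement}
For $k\geq1$ let $\cS_k$ be a collection of subsets of $\R^k$, and let
$\cS=\bigcup_k\cS_k$. Assume the following.
\begin{enumerate}
\item $\cS$ contains the semialgebraic sets, and is closed under finite
intersections, cartesian products and linear bijections.
\item For each $X\in\cS_k$ there is a bound on the number of connected
components of $X\cap E$, where $E$ ranges over the affine subspaces of
$\R^k$.
\item For each $X\in\cS_k$ there is $l\geq k$ such that, for every
$r\in\N$, the set $X$ is the projection to $\R^k$ of the zero set of a
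$C^r$ function $\R^l\lra\R$ whose graph is in $\cS$.
\end{enumerate}
Then the expansion of the real field by all sets in $\cS$ is o-minimal.
\end{Thm}

\section{Absolute sets and differentially algebraic functions.}
\label{absolute}

\begin{Def}
A set $X\subseteq\R^n$ is \emph{absolute} if $(\cR,X)$ is o-minimal for
every o-minimal structure $\cR$. A map is absolute if its graph is.
\end{Def}

\begin{Lem}\label{core}
A set is absolute if and only if it is definable in every maximal
o-minimal structure. Hence the absolute sets are the definable sets of
an o-minimal structure.
\end{Lem}

\begin{proof}
If $X$ is absolute and $\cR$ is maximal, then $(\cR,X)=\cR$. Conversely,
the union of a chain of o-minimal structures is o-minimal, so every
o-minimal $\cR$ is contained in a maximal one. If the latter defines
$X$, then $(\cR,X)$ is o-minimal.
\end{proof}

\begin{Def}
An analytic function $f$ on a connected open set $U\subseteq\R^n$ is
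\emph{differentially algebraic} if the field generated over $\R$ by the
coordinates $x_1,\dots,x_n$ and all partial derivatives
$\partial^\beta f$ has finite transcendence degree.
\end{Def}

\noindent For $n=1$ this says that $Q(x,f,f',\dots,f^{(k)})=0$ for some
nonzero real polynomial $Q$. By the identity theorem, the property can
be tested on any box in $U$.

\section{Transverse flags.}\label{flags}

\noindent In this section we fix $d\geq1$. Let $G_k$ be the Grassmannian
of $k$-dimensional subspaces of $\R^d$. The span of a tuple $\alpha$ of
vectors is denoted by $\langle\alpha\rangle$.

\begin{Def}
Let $\delta>0$. A subspace $P$ of $\R^d$ is \emph{$\delta$-transverse}
to a subspace $V$ if $\dist(v,V)\geq\delta|v|$ for all $v\in P$.
\end{Def}

\noindent This is a closed condition on $P$. It passes to subspaces of
$P$, and it implies $P\cap V=0$.

\begin{Lem}\label{labels}
There are numbers $\delta_0=1$ and $\delta_1,\dots,\delta_d\in(0,1]$,
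finite sets $W_1,\dots,W_d\subseteq\R^d$ and semialgebraic maps
$\ell_j:G_{d-j}\lra W_j$ with the following property. Let
$P\in G_{d-j}$, and let $\alpha\in W_1\times\dots\times W_{j-1}$ be
linearly independent. If $P$ is $\delta_{j-1}$-transverse to
$\langle\alpha\rangle$, then the tuple $(\alpha,\ell_j(P))$ is linearly
independent and $P$ is $\delta_j$-transverse to its span.
\end{Lem}

\begin{proof}
Suppose that the data with index less than $j$ have been chosen. For
$P\in G_{d-j}$, let $A(P)$ be the finite set of independent tuples
$\alpha\in W_1\times\dots\times W_{j-1}$ such that $P$ is
$\delta_{j-1}$-transverse to $\langle\alpha\rangle$. Fix $P_0$. For
$\alpha\in A(P_0)$, the space $P_0\oplus\langle\alpha\rangle$ is a
hyperplane. Choose a vector $w$ outside these finitely many hyperplanes.
Then $(\alpha,w)$ is independent and
$P_0\oplus\langle\alpha,w\rangle=\R^d$ for all $\alpha\in A(P_0)$. So
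there are $\delta\in(0,1]$ and a semialgebraic neighbourhood of $P_0$ on
which $A(P)\subseteq A(P_0)$ and $P$ is $\delta$-transverse to
$\langle\alpha,w\rangle$ for all $\alpha\in A(P_0)$. Finitely many of
these neighbourhoods cover $G_{d-j}$. Let $\delta_j$ be the least of the
corresponding $\delta$, and let $\ell_j(P)$ be the vector attached to
the first of them which contains $P$.
\end{proof}

\begin{Def}\label{epsilon}
Put $\eps_0:=1/2$. For $d\geq1$, fix data as in Lemma \ref{labels} and
put $\eps_d:=\min_{1\leq j\leq d}\delta_j\eps_{d-j}$. Thus
$1/2=\eps_0\geq\eps_1\geq\cdots>0$.
\end{Def}

\section{Maps with an almost definable differential.}\label{fibres}

\noindent In this section and the next two, $\cR$ is a fixed o-minimal
structure, and ``definable'' refers to $\cR$. A \emph{coframe} on a
$d$-dimensional $C^1$ manifold $Y$ is a family $\theta$ of linear
isomorphisms $\theta_y:T_yY\lra\R^d$, $y\in Y$.

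\begin{Prop}\label{multiplicity}
Let $(Y_t,\theta_t)_{t\in T}$ be a definable family of $d$-dimensional
$C^1$ submanifolds of $\R^q$ with coframes. Then there is $N\in\N$ such
that for all $t\in T$, every $C^1$ map $J:Y_t\lra\R^d$ with
\begin{equation}\label{close}
|dJ-\theta_t|\leq\eps_d\,|\theta_t|
\end{equation}
has at most $N$ points in each fibre.
\end{Prop}

\noindent Note that $J$ is not assumed to be definable.

\begin{proof}
We use induction on $d$. The case $d=0$ is uniform finiteness. Let
$d\geq1$.

\smallskip\noindent\emph{Step 1: reductions.}
By (\ref{close}), $J$ is a local diffeomorphism. If one fibre has more
than $N$ points, then so do all nearby fibres. So it suffices to bound
$J^{-1}(p)$ for $p$ outside a null set. Decompose the $Y_t$ uniformly
into $C^1$ cells on which $\theta_t$ is continuous. Cells of dimension
less than $d$ have null images. We may therefore assume that $Y_t$ is a
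connected open subset of $\R^d$ and that $\theta:=\theta_t$ is
continuous. Then $\det dJ$ has constant sign.

For $r>0$, let $K=K_{t,r}$ be the set of $y$ with $|y|\leq r$ such that
the open ball of radius $1/r$ about $y$ lies in $Y_t$. These compact
sets exhaust $Y_t$. It suffices to bound the size of $K\cap J^{-1}(p)$
for almost all $p\in J(K)$, independently of $t$, $r$ and $J$.

\smallskip\noindent\emph{Step 2: a labelled filtration.}
Let $S_0$ be the interior and $B_1$ the boundary of $K$. Let
$1\leq j\leq d$, and suppose that $S_{j-1}$ and a closed definable set
$B_j$ of dimension at most $d-j$ have been defined. Let $S_j$ be the set
of points of $B_j$ having a neighbourhood in which
\begin{itemize}
\item $B_j$ is a $C^1$ submanifold of dimension $d-j$,
\item the \emph{label} $\ell_j(\theta_y(T_yB_j))\in W_j$ does not depend
on $y\in B_j$, and
\item Whitney's condition (a) holds for $(S_{j-1},B_j)$.
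\end{itemize}
Then $S_j$ is open in $B_j$. By cell decomposition and (O2), the closed
set $B_{j+1}:=B_j\setminus S_j$ has dimension less than $d-j$. All these
sets are definable uniformly in $(t,r)$.

By (O1), $K$ has a triangulation compatible with the $B_j$ and with at
most $M$ open simplices, where $M$ does not depend on $(t,r)$. A
$(d-j)$-simplex in $B_j$ is a connected open subset of $S_j$, so it has
a label.

\smallskip\noindent\emph{Step 3: chains.}
We use simplicial chains with integer coefficients, and write $\|c\|$
for the sum of the absolute values of the coefficients of $c$. Let
$c_\emptyset$ be the sum of the $d$-simplices, oriented by $\R^d$. For
$\alpha\in W_1\times\dots\times W_{j-1}$ and $w\in W_j$, let
$c_{\alpha w}$ be the part of $\partial c_\alpha$ which is carried by
the simplices in $S_j$ with label $w$. So $c_\alpha$ has dimension
$d-|\alpha|$, where $|\alpha|$ is the length of $\alpha$, and
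\begin{equation}\label{size}
\sum_{|\alpha|=j}\|c_\alpha\|\leq M':=(d+1)!\,M\qquad(0\leq j\leq d).
\end{equation}

We claim that $\partial c_\alpha$ is carried by $B_{|\alpha|+1}$. This
is clear for $c_\emptyset$. Suppose that it holds for $\alpha$ of length
$j-1$, and let $\tau$ be a $(d-j-1)$-simplex in $S_j$. All
$(d-j)$-simplices of $B_j$ with face $\tau$ have the same label. So the
coefficient of $\tau$ in $\partial c_{\alpha w}$ is either zero or its
coefficient in $\partial\partial c_\alpha=0$. This proves the claim, and
we obtain
\begin{equation}\label{last}
\sum_{w\in W_{|\alpha|+1}}c_{\alpha w}=\partial c_\alpha
\qquad(|\alpha|<d).
\end{equation}
For $i<j$, the chain $c_{w_1\dots w_j}$ is the image of
$\partial c_{w_1\dots w_i}$ under a linear map which depends only on
$w_{i+1},\dots,w_j$. Hence (\ref{last}) and $\partial\partial=0$ give
\begin{equation}\label{inner}
\sum_{w_i\in W_i}c_{w_1\dots w_j}=0\qquad(1\leq i<j).
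\end{equation}

Next we show:
\begin{itemize}
\item[$(*)$] If $|\alpha|=j$ and the simplex $\sigma$ occurs in
$c_\alpha$, then $\alpha$ is linearly independent and
$\theta_y(T_yS_j)$ is $\delta_j$-transverse to $\langle\alpha\rangle$
for all $y\in\sigma$.
\end{itemize}
This is trivial for $j=0$. Let $\alpha=\alpha'w$. Then $\sigma$ is a
face of a simplex $\sigma'$ occurring in $c_{\alpha'}$. Approximate
$y\in\sigma$ by points of $\sigma'$. The induction hypothesis, condition
(a) and the continuity of $\theta$ show that $\theta_y(T_yS_j)$ is
$\delta_{j-1}$-transverse to $\langle\alpha'\rangle$. Since $w$ is the
label of $\sigma$, Lemma \ref{labels} gives $(*)$.

\smallskip\noindent\emph{Step 4: the induction hypothesis.}
Let $\alpha$ be independent, of length $j\geq1$. Let $\pi_\alpha$ be the
orthogonal projection onto $\langle\alpha\rangle^\perp\cong\R^{d-j}$.
Let $Y^\alpha$ be the interior in $S_j$ of the set where
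$\theta_y(T_yS_j)$ is $\delta_j$-transverse to $\langle\alpha\rangle$.
As $(t,r)$ varies, the pairs $(Y^\alpha,\pi_\alpha\theta)$ form a
definable family of $(d-j)$-manifolds with coframes. On $Y^\alpha$ we
have
\[
|d(\pi_\alpha J)-\pi_\alpha\theta|\leq\eps_d|\theta|
\leq\frac{\eps_d}{\delta_j}|\pi_\alpha\theta|
\leq\eps_{d-j}|\pi_\alpha\theta| .
\]
So $\pi_\alpha J$ is a local diffeomorphism on $Y^\alpha$, and its
fibres there have at most $N'$ points, where $N'$ is independent of $t$,
$r$, $\alpha$ and $J$. By $(*)$, each simplex occurring in $c_\alpha$
lies in $Y^\alpha$.

\smallskip\noindent\emph{Step 5: the degree.}
Let $\Delta$ be the simplex whose vertices are a point $o$ and the
elements of the disjoint union of $W_1,\dots,W_d$. In the product
complex $K\times\Delta$, consider the cellular $d$-chain
\[
Z:=\sum_{j=0}^d(-1)^{(d+1)j}\sum_{|\alpha|=j}c_\alpha\times[o,\alpha].
\]
For $\alpha=(w_1,\dots,w_j)$ with $j\geq1$, the boundary of
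$c_\alpha\times[o,\alpha]$ is
\[
\partial c_\alpha\times[o,\alpha]+(-1)^{d-j}c_\alpha\times
\Bigl([\alpha]+\sum_{i=1}^j(-1)^i[o,w_1,\dots,\widehat{w_i},\dots,w_j]\Bigr).
\]
When we sum over $\alpha$, the terms with $i<j$ vanish by (\ref{inner}).
By (\ref{last}), the terms with $i=j$ add up to
$(-1)^d\sum_{|\alpha'|=j-1}\partial c_{\alpha'}\times[o,\alpha']$. In
$\partial Z$ they cancel the terms
$\partial c_{\alpha'}\times[o,\alpha']$ coming from length $j-1$.
Therefore
\begin{equation}\label{boundary}
\partial Z=\sum_{j=1}^d\pm\sum_{|\alpha|=j}c_\alpha\times[\alpha].
\end{equation}

Let $a:\Delta\lra\R^d$ be the affine map with $a(o)=0$ and $a(w)=w$. Let
$\Delta'$ be the union of the closed simplices $[\alpha]$ with $\alpha$
nonempty and independent. Then $a$ has no zero on $\Delta'$, and
$\partial Z$ is carried by $K\times\Delta'$. Choose $\lambda$ such that
$\lambda|a|>\diam J(K)$ on $\Delta'$, and define
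\[
G:K\times\Delta\lra\R^d,\qquad G(y,v):=J(y)+\lambda a(v).
\]
Let $p\in J(K)$. On $K\times\Delta'$, the map $G-p$ is homotopic in
$\R^d\setminus\{0\}$ to $(y,v)\mapsto a(v)$. The projection to $\Delta'$
annihilates all terms of (\ref{boundary}) with $j<d$. By (\ref{size}),
it sends $\partial Z$ to a cycle made of at most $M'$ simplices, counted
with multiplicity. A generic ray from the origin meets the image of each
of them under $a$ at most once. So the winding number of $G(\partial Z)$
about $p$ has absolute value at most $M'$.

Now assume that $p$ is not in the image of any cell of $K\times\Delta$
of dimension less than $d$. This excludes only a null set, since such a
cell is a finite union of $C^1$ manifolds of dimension less than $d$,
and $G$ is $C^1$. We count the solutions of $G=p$ in the open cells of
$Z$. For $\alpha=\emptyset$ they are the points of $K\cap J^{-1}(p)$,
and they all have the same local degree $\pm1$. Consider a cell
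$\sigma\times[o,\alpha]$ of $Z$ with $\alpha\neq\emptyset$. A solution
$(y,v)$ in it satisfies $\pi_\alpha J(y)=\pi_\alpha p$, and $v$ is
determined by $y$. By Step 4 there are at most $N'$ solutions in this
cell, and $G$ is a local diffeomorphism of the cell at each of them.

The winding number is the sum of the local degrees, weighted by the
coefficients of $Z$. With (\ref{size}) we conclude that
$K\cap J^{-1}(p)$ has at most $M'+dM'N'$ points.
\end{proof}

\section{Admissible manifolds.}\label{admissible}

\begin{Def}\label{defadmissible}
Let $L\subseteq\R^q$ be a $C^\infty$ submanifold of codimension $m$. We
call $L$ \emph{admissible over} $\cR$ if for every $\eps>0$ it is
covered by finitely many definable open sets $Q$, each of which carries
a $C^1$ submersion $I:Q\lra\R^m$ and a definable $\R^m$-valued $1$-form
$\theta$ such that
\[
I\text{ is constant on }L\cap Q
\qquad\text{and}\qquad|dI-\theta|\leq\eps|\theta| .
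\]
A $C^\infty$ map is admissible if its graph is.
\end{Def}

\noindent For $\eps<1$ the inequality implies $\ker dI=\ker\theta$. So
$L$ lies in a leaf of a definable foliation of $Q$, while the first
integral $I$ need not be definable. A product of admissible manifolds is
admissible: take products of the sets $Q$, of the maps $I$ and of the
forms $\theta$.

\begin{Prop}\label{components}
Let $L\subseteq\R^q$ be closed and admissible over $\cR$, and let
$(A_t)_{t\in T}$ be a definable family of subsets of $\R^q$. Then the
number of connected components of $A_t\cap L$ is bounded independently
of $t$.
\end{Prop}

\begin{proof}
By compactness of the Grassmannians there is $C\geq1$ such that every
subspace $P$ of $\R^m$ admits a coordinate projection
$\pi:\R^m\lra\R^{\dim P}$ with $|v|\leq C|\pi v|$ on $P$. Apply
Definition \ref{defadmissible} with $\eps=\eps_m/C$. The number of
components is subadditive under finite unions. So we may fix one triple
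$(Q,I,\theta)$ and assume that all $A_t$ lie in $Q$.

We use induction on $d:=\max_t\dim A_t$. The case $d=0$ is uniform
finiteness. Let $d\geq1$. By the induction hypothesis we may discard
definable families of smaller dimension. After cell decomposition we may
thus assume that each $A_t$ is a $C^1$ cell of dimension $d$, and that
$\theta$ has constant rank $e$ on its tangent spaces. If $e=d$, we may
also assume that $|\theta|\leq C|\pi\theta|$ on all $A_t$, for one
coordinate projection $\pi:\R^m\lra\R^d$.

Suppose $e=d$. Then $d\leq m$, the form $\pi\theta$ is a coframe on
$A_t$, and on $A_t$ we have
\[
|d(\pi I)-\pi\theta|\leq\eps|\theta|\leq\eps_d|\pi\theta| .
\]
Since $A_t\cap L$ lies in one fibre of $\pi I$, Proposition
\ref{multiplicity} bounds its size.

Suppose $e<d$. The set $L\cap Q$ is open in a fibre of $I$, because both
are manifolds of the same dimension. By the constant rank theorem,
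$A_t\cap L$ is a closed $C^1$ submanifold of $A_t$, with tangent spaces
$E_z:=T_zA_t\cap\ker\theta_z$ of dimension $d-e\geq1$. Choose a
definable family of $C^1$ diffeomorphisms $\chi_t:A_t\lra\R^d$. For
$u\in\R^d$ put
\[
A'_{t,u}:=\{z\in A_t\mid \chi_t(z)-u\text{ is orthogonal to }
d\chi_t(E_z)\}.
\]
These sets form a definable family. On each component of $A_t\cap L$ the
function $|\chi_t-u|^2$ attains a minimum, and it does so at a point of
$A'_{t,u}$. Hence $A_t\cap L$ has at most as many components as
$A'_{t,u}\cap L$. For fixed $t$ and $z$, the set of $u$ with
$z\in A'_{t,u}$ is an affine subspace of dimension $e<d$. So for each
$t$ there is $u$ with $\dim A'_{t,u}<d$. Now apply the induction
hypothesis to the subfamily of those $A'_{t,u}$ which have dimension
less than $d$.
\end{proof}

\section{The expansion by an admissible map.}\label{expansion}

\begin{Thm}\label{criterion}
Let $\cR$ be o-minimal, and let $U\subseteq\R^n$ be the image of $\R^n$
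under a definable $C^\infty$ diffeomorphism. If $\varphi:U\lra\R^m$ is
admissible over $\cR$, then $(\cR,\varphi)$ is o-minimal.
\end{Thm}

\begin{proof}
The data of Definition \ref{defadmissible} can be pulled back along the
diffeomorphism, so we may assume $U=\R^n$. The graph $L$ of $\varphi$ is
then closed. Let $\cS_k$ consist of the projections to the first $k$
coordinates of the sets
\begin{equation}\label{basic}
A\cap(\R^a\times L^b),
\end{equation}
where $a\geq k$, $b\geq0$, and $A\subseteq\R^{a+b(n+m)}$ is definable in
$\cR$. The collection $\cS$ contains $L$ and all sets definable in
$\cR$. We check the hypotheses of Theorem \ref{complement}.

Hypothesis (1) is immediate, by introducing auxiliary variables. For
(2), intersecting a member of $\cS_k$ with all affine subspaces replaces
$A$ by a definable family. The manifold $\R^a\times L^b$ is closed and
admissible, so Proposition \ref{components} applies. A projection does
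not increase the number of components.

For (3), every definable set is the projection of a closed definable
set. After increasing $a$ we may therefore take $A$ closed. By (O3), $A$
is the zero set of a definable $C^r$ function $h_r$. Write
$(x^i,y^i)\in\R^n\times\R^m$, $1\leq i\leq b$, for the last $b$ blocks
of coordinates. Then
\[
h_r^2+\sum_{i=1}^b|y^i-\varphi(x^i)|^2
\]
is a $C^r$ function on a space whose dimension does not depend on $r$.
Its graph is in $\cS$, and its zero set is (\ref{basic}).
\end{proof}

\section{Main examples of admissible maps.}\label{examples}

\noindent Let $V\subseteq\R^n\times\R^m$ be open, and let
$P=(P_1,\dots,P_n)$ be a tuple of $C^\infty$ maps $V\lra\R^m$. Recall
that the system $dy=P(x,y)\,dx$ is \emph{integrable} if the vector
fields $\xi_i:=\partial/\partial x_i+P_i\cdot\partial/\partial y$
commute.

\begin{Thm}\label{plaques}
Let $\cR$ be o-minimal, and let $dy=P(x,y)\,dx$ be an integrable
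$C^\infty$ system which is definable in $\cR$. Let $\varphi$ be a
solution on a neighbourhood of the closure of a box $B$. Then
$(\cR,\varphi|_B)$ is o-minimal. In particular, if $P$ is Nash, then
$\varphi|_B$ is absolute.
\end{Thm}

\begin{proof}
Put $\theta:=dy-P\,dx$ and let $\eps>0$. Let $z$ be a point of the graph
of $\varphi$ over $\overline B$. By the theorem of Frobenius there is a
submersion $I$ near $z$ with $dI=H\theta$, where $H$ is a continuous
invertible matrix. Multiplying $I$ by a constant matrix, we arrange
$H(z)=1$. On a small box $Q$ about $z$ we then have
$|dI-\theta|\leq\eps|\theta|$, and $I$ is constant on the part of the
graph in $Q$. Finitely many such boxes cover the graph over
$\overline B$. So $\varphi|_B$ is admissible, and Theorem
\ref{criterion} applies.
\end{proof}

An analytic map $\varphi$ on a connected open set $U\subseteq\R^n$ is a
\emph{Noetherian chain} if it solves a system $dy=P(x,y)\,dx$ with $P$
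polynomial. This system need not be integrable.

\begin{Cor}\label{noetherian}
The restriction of a Noetherian chain to a closed box in its domain is
absolute.
\end{Cor}

\begin{proof}
Let $X\subseteq\C^{n+m}$ be the Zariski closure of the graph $L$. Its
ideal is stable under the $\xi_i$. So their local flows preserve $X$,
and hence preserve its regular points. Some point of $L$ is regular on
$X$, and any two points of $L$ are joined by a sequence of such flows.
Thus all points of $L$ are regular. Near a point of $L$, the set
$X\cap\R^{n+m}$ is therefore a Nash manifold to which the $\xi_i$ are
tangent. The $x_i$ and a subtuple $y'$ of $y$ are coordinates on it. The
brackets $[\xi_i,\xi_k]$ vanish on $L$, hence on $X$. So the components
of $\varphi$ indexed by $y'$ solve an integrable Nash system, and the
other components are Nash functions of these and of $x$. By Theorem
\ref{plaques}, $\varphi$ is absolute near each point. We conclude by
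compactness and Lemma \ref{core}.
\end{proof}

\begin{Cor}\label{sufficient}
Let $f$ be analytic and differentially algebraic on a connected open set
$U\subseteq\R^n$. Then there is an analytic function $D\neq0$ on $U$
such that $f$ is absolute on every closed box in $U$ on which $D$ has no
zero.
\end{Cor}

\begin{proof}
Among the partial derivatives of $f$, choose a transcendence basis
$\varphi=(\varphi_1,\dots,\varphi_m)$ over $\R(x)$ of the field which
they generate. For each $h$ among $f$ and the $\partial_i\varphi_k$,
choose a polynomial $Q_h(x,y,T)$ with $Q_h(x,\varphi,h)=0$ and
$\partial_TQ_h(x,\varphi,h)\neq0$. Let $D$ be the product of the
functions $\partial_TQ_h(x,\varphi,h)$.

Let $D(a)\neq0$. By the implicit function theorem there are Nash maps
$F$ and $P$ on a box about $(a,\varphi(a))$ such that $f=F(x,\varphi)$
and $d\varphi=P(x,\varphi)\,dx$ near $a$. The coefficients of the
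brackets $[\xi_i,\xi_k]$ are Nash functions which vanish on the graph of
$\varphi$ near $a$. This graph is Zariski dense in $\R^{n+m}$, whereas
the zero set of a nonzero Nash function on a box is not. So the system
is integrable, and $f$ is absolute near $a$ by Theorem \ref{plaques}.
Again we conclude by compactness.
\end{proof}

The criterion also applies at some singular points. We identify $\C$
with $\R^2$.

\begin{Prop}\label{fuchs}
Let $A$ be a square matrix of complex rational functions, with at most a
simple pole at $0$, whose residue at $0$ has real eigenvalues. Let $U$
be a sufficiently small open half-disc with centre $0$. Then every
solution of $y'=Ay$ on $U$ is absolute.
\end{Prop}

\begin{proof}
The system has a fundamental matrix $T(z)z^\Lambda$, where $T$ is
meromorphic at $0$ and $\Lambda$ is a constant matrix with real
eigenvalues. We take $U$ so small that $T$ is holomorphic and invertible
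on $\overline U\setminus\{0\}$. Let $\cR$ be o-minimal. By \cite{S} we
may assume that $\cR$ defines $\exp$ and $\arctan$, and hence
$z^\Lambda$ on $U$.

Put $\omega:=dy-Ay\,dz$ and $I(z,y):=z^{-\Lambda}T(z)^{-1}y$. The map
$I$ is a submersion which is constant on the graph of each solution, and
$dI=z^{-\Lambda}T^{-1}\omega$. Let $T_0$ be a truncation of the Laurent
series of $T$ of high order. The form
$\theta:=z^{-\Lambda}T_0^{-1}\omega$ is definable near $0$, and
\[
dI=(z^{-\Lambda}T^{-1}T_0z^\Lambda)\,\theta .
\]
The matrix in brackets tends to $1$ as $z\to0$ in $U$, because
$z^{\pm\Lambda}$ grows at most like a power of $1/|z|$. So, given
$\eps$, we have $|dI-\theta|\leq\eps|\theta|$ for $|z|<\rho$, say. On
the part of $U$ where $|z|\geq\rho/2$, the matrix $z^{-\Lambda}T^{-1}$
is uniformly continuous and has bounded inverse. There we use finitely
many small discs, and on each of them the product of $\omega$ with a
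constant matrix. Thus every solution is admissible, and Theorem
\ref{criterion} applies.
\end{proof}

\begin{Ex}\label{modular}
Let $F(\lambda):={}_2F_1(\frac12,\frac12;1;\lambda)$. The functions
$F(\lambda)$ and $F(1-\lambda)$ solve a hypergeometric equation whose
exponents at $0$, $1$ and $\infty$ are real. Cover the Riemann sphere by
finitely many small discs and apply Proposition \ref{fuchs}, in a local
coordinate, at their centres. It follows that both functions are
absolute on $\C\setminus((-\infty,0]\cup[1,\infty))$. The quotient
$\tau=iF(1-\lambda)/F(\lambda)$ maps this domain bijectively onto a
region containing the standard fundamental domain of
$\mathrm{SL}_2(\mathbb{Z})$, and $j(\tau)$ is a rational function of
$\lambda$. So \emph{the restriction of $j$ to the standard fundamental
domain is absolute}. Its definability in $\R_{\mathrm{an},\exp}$ is well
known (cf.\ \cite{PS}), but this does not give absoluteness, in view of
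\cite{LG}.
\end{Ex}

\section{Structures omitting given functions.}\label{omitting}

\noindent For $g\in C^\infty(\R)$ and $x\in\R^n$, let $j^mg(x)$ be the
tuple of the $n(m+1)$ numbers $g^{(k)}(x_i)$, where $0\leq k\leq m$ and
$1\leq i\leq n$. We use Le Gal's theorem on strongly transcendental
functions.

\begin{Thm}[\cite{LG}]\label{legal}
Let $g\in C^\infty(\R)$. Suppose that for every tuple
$x=(x_1,\dots,x_n)$ of distinct reals there is $C\in\N$ such that
\[
\trdeg_\Q\Q(x,j^mg(x))\geq n(m+2)-C\qquad\text{for all }m\in\N .
\]
Then the expansion of the real field by $g|_{[0,1]}$ is o-minimal.
\end{Thm}

\begin{Def}
A function is \emph{weakly smooth} at a point if for every $k$ it is
$C^k$ on some neighbourhood of the point.
\end{Def}

The next proof is a variant of the genericity argument in \cite{LG}.

\begin{Prop}\label{kill}
Let $E\subseteq\R$ be closed and discrete. For $c\in E$, let $h_c$ be a
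function of one variable which is weakly smooth at $c$. Assume that the
family of all numbers $c$ and $h_c^{(k)}(c)$, for $c\in E$ and
$k\geq0$, is algebraically independent over $\Q$. Then there is an
o-minimal structure $\cR$ such that no o-minimal expansion of $\cR$
defines any $h_c$ on a neighbourhood of $c$.
\end{Prop}

\begin{proof}
Let $K$ be the countable field generated by these numbers. Let $\cG$ be
the set of $g\in C^\infty(\R)$ which have the same Taylor series as
$h_c$ at each $c\in E$. By Borel's theorem, $\cG$ is a nonempty closed
affine subspace of the Fr\'echet space $C^\infty(\R)$. We show that a
generic $g\in\cG$, in the sense of Baire, has two properties.

\smallskip\noindent
(1) \emph{For all distinct $x_1,\dots,x_n\notin E$ and all $m$ we have
$\trdeg_KK(x,j^mg(x))\geq n(m+1)$.}

Fix disjoint closed intervals $I_1,\dots,I_n$ with rational endpoints
which miss $E$. Fix also a real algebraic set $X\subseteq\R^{n(m+2)}$,
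defined over $K$, of dimension less than $n(m+1)$. There are countably
many such choices. The set of $g\in\cG$ with $(x,j^mg(x))\in X$ for some
$x\in\prod I_i$ is closed, and it suffices to show that it has empty
interior. Choose smooth functions $\chi_i$, equal to $1$ near $I_i$,
with disjoint compact supports which miss $E$. For a tuple $p$ of
polynomials $p_1,\dots,p_n$ of degree at most $m$, put
$g_p:=g+\sum\chi_ip_i$. For $x$ near $\prod I_i$, the map
$(x,p)\mapsto(x,j^mg_p(x))$ is a diffeomorphism. So the preimage of $X$
is a finite union of manifolds of dimension less than $n(m+1)$, and its
projection to the space of all $p$ is a null set. Hence there are
arbitrarily small $p$ for which $g_p$ is not in our closed set.

\smallskip\noindent
(2) \emph{For each $c\in E$, the function $g-h_c$ takes both signs
arbitrarily close to $c$ on the right.}

Fix $c$, a sign $\pm$, and a small $\eta>0$. The set of $g\in\cG$ with
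$\pm(g-h_c)>0$ somewhere on $(c,c+\eta)$ is open. To see that it is
dense, take $g\in\cG$ and a smooth $\chi$ with support in
$(-\frac12,\frac12)$ and $\chi(0)=1$. For small $s>0$, add to $g$ the
function
\[
x\longmapsto\pm\bigl(|g-h_c|(c+s)+e^{-1/s}\bigr)\,
\chi\Bigl(\frac{x-c-s}{s}\Bigr).
\]
The sum is in $\cG$ and gives the required sign at $c+s$. Since
$|g-h_c|(c+s)=o(s^k)$ for all $k$, the added function tends to $0$ in
$C^\infty(\R)$ as $s\to0$.

\smallskip
Take $g$ with (1) and (2). If a tuple $x$ of distinct reals has $n$
entries outside $E$ and $n'$ entries in $E$, then
\[
\trdeg_\Q\Q(x,j^mg(x))\geq n'(m+2)+n(m+1)=(n+n')(m+2)-n .
\]
So Theorem \ref{legal} applies to $g$, and also to $g(2kx-k)$ for every
integer $k\geq1$. Let $\cR$ be the expansion of the real field by all
$g|_{[-k,k]}$. It is the union of a chain of o-minimal structures, hence
o-minimal. By (2) it has the required property.
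\end{proof}

\begin{Cor}\label{countable}
Consider countably many analytic functions on open intervals, none of
which is differentially algebraic. Then there is a maximal o-minimal
structure which defines none of them on any open interval.
\end{Cor}

\begin{proof}
Enumerate the pairs $(h_k,I_k)$ consisting of one of the functions and
an open interval with rational endpoints in its domain. A nontrivial
polynomial relation between $x$ and finitely many derivatives of $h_k$
holds at only countably many points. So we can choose $c_k\in I_k$
successively, in such a way that all the numbers $c_k$ and
$h_k^{(i)}(c_k)$ are algebraically independent. Translate each pair
$(h_k,c_k)$ by an integer, so that the points $c_k$ tend to infinity.
Apply Proposition \ref{kill} and take a maximal o-minimal expansion.
\end{proof}

\begin{Ex}
The functions $\Gamma$ and $\zeta$ are not differentially algebraic
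(\cite{H}, \cite{O}). So there is a maximal o-minimal structure which
defines neither of them on any open interval, although each of them is
definable on a half-line in some o-minimal structure (\cite{DS1},
\cite{DS2}).
\end{Ex}

\section{The characterization of locally absolute functions.}
\label{characterization}

\begin{Thm}\label{main}
Let $U\subseteq\R^n$ be a nonempty open set and let $f:U\lra\R$ be any
function. The following are equivalent.
\begin{enumerate}
\item There is a box $B\subseteq U$ such that $(\cR,f|_B)$ is o-minimal
for every o-minimal structure $\cR$.
\item There is a box $B\subseteq U$ such that $f|_B$ is definable in
every maximal o-minimal structure.
\item There is a box $B\subseteq U$ on which $f$ is analytic and
differentially algebraic.
\end{enumerate}
If $U$ is connected and $f$ is analytic, then these conditions hold if
and only if $f$ is differentially algebraic. In that case $f$ is
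absolute on every closed box in $U$ which avoids a certain proper
analytic subset.
\end{Thm}

\begin{proof}
Lemma \ref{core} gives the equivalence of (1) and (2), and Corollary
\ref{sufficient} shows that (3) implies (1). The last two assertions
then follow from the equivalence and the same corollary. It remains to
deduce (3) from (1).

Let $f|_B$ be absolute. It is definable in an o-minimal structure, so
for each $k$ it is $C^k$ on a dense open subset of $B$. Hence $f$ is
weakly smooth at all points of a comeagre set $B^\infty\subseteq B$. Fix
$i\leq n$ and let $a\in B^\infty$. The restriction of $f$ to the line
through $a$ in the $i$-th direction is absolute. By Proposition
\ref{kill} with $E=\{a_i\}$, there is a nonzero polynomial $Q$ over $\Q$
such that
\begin{equation}\label{relation}
Q(x_i,f,\partial_if,\dots,\partial_i^kf)=0
\end{equation}
at the point $a$. By Baire's theorem, one polynomial $Q$ works on a
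dense subset of some box. We shrink this box so that $f$ is $C^k$ on it.
Then (\ref{relation}) holds on all of it.

Among all nonzero polynomials for which (\ref{relation}) holds on some
box in $B$ where $f$ is $C^k$, take $Q$ of least degree. It cannot
depend on $x_i$ alone. Let $\partial_i^{k_i}f$ be the highest derivative
which occurs in it. By minimality, the partial derivative of $Q$ in this
variable does not vanish identically along $f$. By the implicit function
theorem we have, on a smaller box,
\begin{equation}\label{solved}
\partial_i^{k_i}f=H_i(x_i,f,\partial_if,\dots,\partial_i^{k_i-1}f)
\end{equation}
with $H_i$ Nash. We do this for $i=1,\dots,n$ in turn, shrinking $B$
each time. Finally we shrink $B$ so that $f$ is $C^{k_1+\dots+k_n}$ on
it. If some $k_i$ is zero, then $f$ is Nash on $B$ and we are done.

Otherwise, let $\varphi:B\lra\R^m$ be the tuple of all
$\partial^\beta f$ with $\beta_i<k_i$ for every $i$. Consider a
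derivative $\partial_i\partial^\beta f$ of one of its components. If
$\beta_i+1<k_i$, this is again a component. If $\beta_i+1=k_i$, we
obtain it by differentiating (\ref{solved}) $\beta_l$ times in $x_l$ for
each $l\neq i$. By the chain rule the result is a Nash function of $x_i$
and of components of $\varphi$. So near a point $a\in B$ we have
\[
d\varphi=P(x,\varphi)\,dx
\]
with $P$ Nash. For small $v\in\R^n$, the curve
$s\mapsto\varphi(a+sv)$ solves the analytic initial value problem
$y'=P(a+sv,y)v$, $y(0)=\varphi(a)$. Its value $\varphi(a+v)$ at $s=1$
depends analytically on $v$. Thus $f$ is analytic on a box about $a$.

On this box every partial derivative of $f$ is a Nash function of
$(x,\varphi)$. So $x$ and any finitely many partial derivatives of $f$
map the box into a semialgebraic set of dimension at most $n+m$. The
Zariski closure of this set also has dimension at most $n+m$. Hence the
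field generated by $x$ and all $\partial^\beta f$ has transcendence
degree at most $n+m$ over $\R$.
\end{proof}

\begin{Rem}
Theorem \ref{main} is local, and the restriction to a box cannot be
dropped. The function $\sin(1/x)$ on $(0,1)$ is differentially algebraic
and is not definable in any o-minimal structure. Theorem \ref{criterion}
gives a sufficient condition at the boundary of the domain, as in
Example \ref{modular}. We do not obtain a necessary and sufficient
condition there.
\end{Rem}

\end{document}
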